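# Bose Glass at the Mott Boundary of a Disordered Boson Hubbard Model in Two Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the boundary of the Mott phase of the disordered boson Hubbard model at zero temperature. In two dimensions we prove that every Mott interval of the chemical potential is flanked by a Bose glass, which is gapless and compressible, with exponentially decaying correlations and zero stiffness. The result holds for arbitrarily weak disorder, includes the uniform distribution, and needs neither small hopping nor a genericity assumption. If the distribution vanishes fast enough at its edges, the result extends to the tips of the lobes and to every dimension. The glass then has width at least $c\Delta^{\kappa}$ at disorder strength $\Delta$, with $\kappa$ arbitrarily close to 1 for smooth distributions. The main tool is a Simon–Lieb inequality for interacting bosons in an arbitrary potential.

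---

Repulsive lattice bosons in a random potential are expected to have three kinds of ground state [1]: a superfluid (SF), a gapped Mott insulator (MI), and a gapless insulator called the Bose glass (BG). Whether the MI can border on the SF was long disputed. Simulations of the two-dimensional link-current model suggested a direct transition at the tip of the Mott lobe [2]. Lee, Cha and Kim [3] reported that, for weak uniform disorder, the direct transition also occupies part of the sides of the lobe and ends on a multicritical line.

Larger simulations [4] and rare-region arguments [1,5] contradict this picture. The strongest general argument is the theorem of inclusions of Pollet, Prokof'ev, Svistunov and Troyer [6,7], which excludes a direct transition for generic disorder. It assumes, on physical grounds, that the critical surface depends continuously on the disorder distribution and that the given distribution is not an extremum of that dependence. It gives no bound on the correlations in the intervening phase or on its width. The proofs of ground-state localization known to us concern one-dimensional hard-core bosons [8], or rotors with random couplings and no random chemical potential [9].

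In this work, we derive the intervening BG from the Hamiltonian. We first obtain an inequality of Simon–Lieb type [10] that does not require particle-hole symmetry. (For related inequalities in the quantum XY model, see [11].) It yields a finite-size criterion for localization. We then verify the criterion on the Mott boundary, without needing to know where that boundary lies.

We consider the Hamiltonian
$$
H=\frac U2\sum_x n_x^2-\sum_x\mu_xn_x-\frac t2\sum_{\langle x,y\rangle}(b_x^\dagger b_y+b_y^\dagger b_x) \tag{1}
$$
on a $d$-dimensional torus of side $L$, with $U=1$, $t>0$ and $\mu_x=\mu+v_x$. The variables $v_x/\Delta$ are independent, with a fixed probability density of bounded variation whose support is $[-1,1]$. The uniform distribution is an example. We write $|x-y|$ for the maximum-norm distance and $B_r(x)$ for the cube of radius $r$.

Let $E_N$ be the lowest energy with $N$ bosons, with $E_{-1}=\infty$. By the Perron–Frobenius theorem, its eigenvector $\Omega_N$ is unique and positive in the occupation basis. Choose $N$ to minimize $E_N$, take expectations in $\Omega=\Omega_N$, and put
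$$
K=H-E_N\ge0,\qquad \Gamma_\pm=E_{N\pm1}-E_N,\qquad \Gamma=\min(\Gamma_+,\Gamma_-).
$$
Phase coherence is measured by the symmetric function
$$
M(x,y)=\sup_{\tau\ge0}\max\{\langle b_xe^{-\tau K}b_y^\dagger\rangle,\ \langle b_x^\dagger e^{-\tau K}b_y\rangle\}. \tag{2}
$$

A point $(t,\mu,\Delta)$ is *Mott* if $\limsup_{L\to\infty}\mathbb P(\Gamma\ge\epsilon)>0$ for some $\epsilon>0$. A *Mott interval* is a maximal interval of such $\mu$ at fixed $t$ and $\Delta$. A point is *localized* if, for some $\xi<\infty$ and uniformly in the torus,
$$
\mathbb P\big[M(x,y)>e^{-r/\xi}\big]=O(r^{-\infty}),\qquad r=|x-y|. \tag{3}
$$
Here $O(r^{-\infty})$ means $O(r^{-q})$ for every $q$. Equation (3) excludes off-diagonal long-range order. We show below that it also implies zero stiffness and the existence of the limiting density $\bar n$. A *BG interval* is an interval of localized, non-Mott values of $\mu$ on which $\bar n$ is strictly increasing. This is the sense in which we use the word compressible.

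**Theorem 1.** *Let $d\le2$ and $t,\Delta>0$. Every finite endpoint $\mu_*$ of a Mott interval has a neighborhood in $(t,\mu,\Delta)$ consisting of localized points. The Mott interval is adjoined at $\mu_*$ by a BG interval.*

**Theorem 2.** *Let $d\ge1$, and suppose that $\mathbb P(|v_x|>(1-s)\Delta)\le C_0s^\alpha$ for all $s>0$, with $\alpha>d$. Fix $\kappa>\alpha/(\alpha-d)$ and a bounded parameter region. There is $c>0$ such that the following holds in that region. If $(t,\mu_*)$ lies in the closure of the Mott set at disorder $\Delta$, then every point $(t,\mu,\Delta)$ with $|\mu-\mu_*|\le c\Delta^\kappa$ has a localized neighborhood. Each Mott interval is flanked by BG intervals of width at least $c\Delta^\kappa$.*

Theorem 1 excludes, for the Hamiltonian (1), the direct transition and the multicritical line proposed in [3] on the sides of the lobes. For the uniform distribution, our proofs do not cover the tip itself, where the Mott interval shrinks to a point, or dimensions $d\ge3$. We do not treat the link-current approximation to (1).

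We begin with bounds valid for every potential. Throughout, $t$ and $|\mu_x|$ lie in a fixed bounded range, and the constants $c,C$ do not depend on the volume. A *source* is an operator $b_x$ or $b_x^\dagger$ inserted at an imaginary time. Products of sources are time ordered, with a fixed order at equal times. For sources $X,Y$ separated by a time $\tau$,
$$
\langle n_x\rangle\le C,\qquad n_x\le K+C,\qquad 0\le\langle XY\rangle\le Ce^{-\Gamma|\tau|}. \tag{4}
$$
Indeed, at the site of largest density, $\langle b_x^\dagger[H,b_x]\rangle\ge0$ gives $\langle n_x\rangle^2\le(\frac12+\mu_x+dt)\langle n_x\rangle$. Applying this bound to the ground state of $H-n_x$ gives the second inequality. The third follows from positivity and the Schwarz inequality.

For higher moments, let $\nu_x=n_x+1$, let $P_E$ project onto $K\le E$, and put $u_k=\max_x\|\nu_x^kP_E\|$. For $k\ge\frac12$,
$$
\|[K,\nu_x^k]P_E\|\le C_k\sum_{y\sim x}\|\nu_x^{k-1/2}\nu_y^{1/2}P_E\|\le C_ku_k .
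$$
Applying $\nu_x\le K+C$ to the vectors $\nu_x^kP_E\Phi$ therefore gives $u_{k+1/2}^2\le C_k(1+E)u_k^2$, also for $k=0$. Hence $u_k\le C_k(1+E)^k$. Summing over dyadic energy shells,
$$
\|\nu_x^k(K+1)^{-k-1}\|\le C_k. \tag{5}
$$

Our structural input is a Lee–Yang property. Take (1) on any finite graph. For a finite set $\eta$ of sources with times in $[-\beta,\beta]$, let $A(\eta)\ge0$ be the amplitude to evolve from the empty lattice to the empty lattice with $\eta$ inserted. It vanishes unless $\eta$ contains equally many creation and annihilation operators. We write $\triangle$ for the symmetric difference.

**Lemma 1.** *For $X\in\eta\triangle\zeta$,*
$$
\sqrt{A(\eta)A(\zeta)}\le\sum_{V\in\eta\triangle\zeta,\ V\ne X}\sqrt{A(\eta\triangle\{X,V\})\,A(\zeta\triangle\{X,V\})}. \tag{6}
$$

The stability-preserving operations used here are classical [12], and such exchange inequalities are known for stable polynomials [13]. We include a proof.

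*Proof.* Call a polynomial stable if it has no zero when all its variables have positive real part. By Hurwitz's theorem, a nonzero limit of stable polynomials of bounded degree is stable. Represent $b_x^\dagger$ by $z_x$ and $b_x$ by $\partial_x$.

If $f$ is stable, factorization in $z_x$ shows that $\mathrm{Re}(\partial_xf/f)\ge0$. Thus $1+hb_x$, $1+hb_x^\dagger$ and $1+an_x$ preserve stability for $\mathrm{Re}\,h>0$ and $a>0$. The hopping and potential evolutions preserve it because they are invertible linear substitutions with nonnegative coefficients. So does the interaction, since
$$
e^{-sn^2/2}=\lim_{k\to\infty}[(1+an)e^{-an}]^k,\qquad a=\sqrt{s/k}.
$$
By the Trotter formula, $e^{-sH}$ preserves stability. Insert a factor $1+h_VV$ for each source in a finite collection, and let $z\to0$ at the end. It follows that $P(h)=\sum_\eta A(\eta)\prod_{V\in\eta}h_V$ is stable.

Assume that the left side of (6) is positive. For each $V\in\zeta$, replace $h_V$ by $1/h_V$ and multiply by $h_V$. This preserves stability and evenness, and reduces the claim to $\zeta=\emptyset$.

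Now set $h_V=0$ outside $\eta$, and $h_V=sc_V$ with $c_V>0$ on $\eta\setminus\{X\}$. Then $P=P_e(s)+h_XP_o(s)$, with $P_e$ even and $P_o$ odd. Stability implies that $P_o/P_e$ is analytic with nonnegative real part for $\mathrm{Re}\,s>0$. By Harnack's inequality, $P_o/(sP_e)$ is nonincreasing for $s>0$. Comparing $s\to\infty$ with $s\to0$ gives
$$
A(\eta)A(\emptyset)\le\Big[\sum_Vc_VA(\{X,V\})\Big]\Big[\sum_Vc_V^{-1}A(\eta\setminus\{X,V\})\Big].
$$
The infimum over the $c_V$ gives (6). ∎

Sources at times $\pm\beta$ prepare any occupation state, and $\beta\to\infty$ projects that state onto $\Omega_N$. Let $X,X'$ annihilate and $Y,Y'$ create. For a neutral product $O$ of further sources, write $\langle\cdots\rangle_O=\langle O\cdots\rangle$. Apply (6) to the pairs $(XYX'Y',\emptyset)$ and $(XY,X'Y')$, with the further sources added to both sets. This gives
$$
\Big|\sqrt{\langle XYX'Y'\rangle_O\langle1\rangle_O}-\sqrt{\langle XY\rangle_O\langle X'Y'\rangle_O}\Big|\le\sqrt{\langle XY'\rangle_O\langle X'Y\rangle_O}. \tag{7}
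$$
It holds in every sector $N$, and also at finite $\beta$. We draw two spectral consequences; related ones for other stability-preserving evolutions appear in [14,15].

First, $\langle b_x(\tau)^2b_x^\dagger(0)^2\rangle\le4\langle b_x(\tau)b_x^\dagger(0)\rangle^2$. Letting $\tau\to\infty$ shows that $E_N$ is convex in $N$. The minimizing sector therefore remains minimal exactly for uniform shifts of the potential in $[-\Gamma_-,\Gamma_+]$. In particular, Mott intervals are open.

Second, the gap above $\Omega$ within its own sector is at least
$$
\Gamma_0=(\Gamma_++\Gamma_-)/2. \tag{8}
$$
To see this, let $P,P'$ be monomials in the $n_x$ that do not vanish on the sector. Put $R(P,P')=\langle Pe^{-\tau K}P'\rangle/(\langle P\rangle\langle P'\rangle)$, which tends to 1 as $\tau\to\infty$. By (7),
$$
R(Pn_x,P'n_y)R(P,P')=R(Pn_x,P')R(P,P'n_y)+O(e^{-\Gamma_0\tau}).
$$
Since $R(1,P)=R(P,1)=1$, induction on the degrees gives $R=1+O(e^{-\Gamma_0\tau})$. The vectors $P\Omega$ span the sector, which proves the claim.

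We also need a Wegner estimate. Let the potentials on a torus $\Lambda$ be independent and identically distributed (i.i.d.), with a density of total variation $D$. If $\Gamma<g\le1$, the ground-state particle number increases by at least one between the shifts $-g$ and $g$. This number is at most $C|\Lambda|$, and the two shifted laws differ in $L^1$ by at most $2gD|\Lambda|$. Hence
$$
\mathbb P(\Gamma<g)\le CD|\Lambda|^2g. \tag{9}
$$

We now come to the Simon–Lieb inequality. It compares a system with a *reference* system that agrees with it only on a cube.

**Lemma 2.** *Let systems 1 and 2 be tori of side at least $2L$, with the same $t$ and the same potential on $B=B_{L-1}(x)$. Let $\partial$ be the set of sites at distance $L-1$ or $L$ from $x$. Suppose that system 2 has $\Gamma\ge g$ and $M(x,u)\le m$ for all $u\in\partial$, where $0<g\le1$ and $0<m\le1/e$. Put*
$$
\theta=CL^{2d}\,m\,[g^{-1}\ln(1/m)]^3 .
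$$
*There is a probability measure $\pi$ on the time axis such that, for a source $X$ at $(x,0)$ and any source $Y$,*
$$
\langle XY\rangle_1^{1/2}\le\mathbf 1_{Y\in B}\langle XY\rangle_2^{1/2}+\Big[\theta\int G(\sigma)\,\pi(d\sigma)\Big]^{1/2}. \tag{10}
$$
*Here $G(\sigma)$ is the maximum of $\langle VY\rangle_1$ over sources $V$ on $\partial$ at time $\sigma$.*

*Proof.* Obtain each ground state from an evolution over $[-\beta,\beta]$ that starts and ends in an occupation state with $B$ empty. Each directed bond across the boundary of $B$ contributes a hopping operator $\frac t2V\bar V$, with $V$ inside and $\bar V$ outside. Expand in these operators. The Dyson series is an integral over finite sets of boundary sources. Its integrand is the amplitude $A$ of the isolated cube times a nonnegative exterior weight. The same $A$ occurs in both systems.

Let $\eta$ be the boundary set of system 1 with $X,Y$ inserted, and let $\zeta$ be that of system 2 with nothing inserted. Let $\eta^*$ consist of $\eta$, $X$, and also $Y$ if it lies in $B$. Apply (6) to $\eta^*$ and $\zeta$, and use Minkowski's inequality in $L^2$ of the exterior weights.

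The term $V=Y$, if present, moves $X$ and $Y$ to system 2 and gives the first term of (10). Put $\phi(\sigma)=1+\sigma^2$, and let $\sigma_V$ be the time of $V$. The square of the sum of the other terms is at most
$$
\sum_{V,W\in\eta\cup\zeta}\frac{\phi(\sigma_V)}{\phi(\sigma_W)}\,A(\eta^*\triangle\{X,V\})\,A(\zeta\triangle\{X,V\}).
$$

Now resum both series at fixed $V,W$. If $V\in\eta$, system 1 is left with the unpaired sources $\bar V,Y$, and system 2 receives $X,V$. If $V\in\zeta$, the roles of $V$ and $\bar V$ are interchanged. A term $W\ne V$ inserts one more hopping operator in one of the systems. After division by the two partition functions, the integrands are therefore
$$
\langle\bar VY\rangle_1\langle XV\rangle_2,\qquad
\langle\bar VYW\bar W\rangle_1\langle XV\rangle_2,\qquad
\langle\bar VY\rangle_1\langle XVW\bar W\rangle_2,
$$
and the same with $V\leftrightarrow\bar V$.

By (7), each four-point function is at most twice the sum of its pairings. At finite $\beta$, the integrands are thus bounded by a volume-dependent constant times $e^{-g|\sigma_V|}$, uniformly in $\beta$. We may let $\beta\to\infty$ by dominated convergence.

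Put $k(\sigma)=\min(m,e^{-g|\sigma|})$. By (4) and (7), the factors from system 2 are at most $Ck(\sigma_V)$, where we use $|\sigma_W|+|\sigma_V-\sigma_W|\ge|\sigma_V|$. The factors from system 1 are at most $C[G(\sigma_V)+G(\sigma_W)]$. The total, including the terms $W=V$, is bounded by
$$
CL^{2d}\iint\frac{\phi(\sigma)k(\sigma)}{\phi(\sigma')}\,[G(\sigma)+G(\sigma')]\,d\sigma\,d\sigma'.
$$
Since $\int\phi k\le Cm[g^{-1}\ln(1/m)]^3$, this proves (10). ∎

Call a site $x$ *$(L,a)$-good* if the potential on $B_{L-1}(x)$ extends to some reference torus with $\theta\le e^{-a}$. This property depends only on the potential in that cube. For a good site, (10) gives
$$
M(x,y)\le e^{-a}\max_{|u-x|\le L}M(u,y),\qquad |x-y|\ge L, \tag{11}
$$
whatever the potential is elsewhere. This locality permits a multiscale argument in the manner of [16].

**Lemma 3.** *There are constants $L_*$ and $p_*>0$ with the following property. Let the potential be i.i.d. with a density of variation $D$, and let $L_0\ge\max(L_*,D)$. Suppose that, with probability greater than $1-p_*$, all sites of $B_{L_0}(0)$ are $(L_0,(4d+4)\ln L_0)$-good. Then, for every $q$,*
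$$
\mathbb P\big[M(x,y)>e^{-r/L_0}\big]\le C_q(L_0/r)^q,\qquad r=|x-y|. \tag{12}
$$
*The potential outside $B_{2r}(x)$ may be arbitrary.*

*Proof.* Put
$$
Q_k=100\cdot2^k,\qquad L_{k+1}=Q_kL_k,\qquad a_0=(4d+4)\ln L_0,\qquad a_{k+1}=(Q_k-12)a_k.
$$
Then $a_k/L_k\ge\frac34a_0/L_0$. Since $a_k\ge88^ka_0$, a large $L_*$ ensures that, for all $k$,
$$
CL_0L_{k+1}^{2d}(Q_ka_k)^3\le e^{a_k/2}. \tag{13}
$$
Let $p_k$ be the probability that a cube of radius $L_k$ contains a site that is not $(L_k,a_k)$-good.

Cover $B_{4L_{k+1}}(0)$ by at most $(9Q_k)^d$ such cubes. Cubes whose centers are more than $4L_k$ apart are independent. Except with probability $(9Q_k)^{2d}p_k^2$, all bad sites therefore lie in a set of diameter $6L_k$.

Use $B_{4L_{k+1}}(0)$ with periodic boundary conditions as the reference. Take $x\in B_{L_{k+1}}(0)$, and $u$ at distance $L_{k+1}-1$ or $L_{k+1}$ from $x$. As long as the two arguments of $M$ are more than $6L_k$ apart, one of them is good and can be moved by (11). This can be done $Q_k-7$ times, so $M(x,u)\le e^{-(Q_k-8)a_k}$.

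By (9) and (13), the reference has $\Gamma\ge e^{-a_k}$ except with probability $e^{-a_k/2}$. With these two bounds, (13) gives $\theta\le e^{-a_{k+1}}$. Thus
$$
p_{k+1}\le(9Q_k)^{2d}p_k^2+e^{-a_k/2}.
$$
For $\tilde p_k=2(18Q_k)^{2d}p_k$ and large $L_*$, this implies $\tilde p_{k+1}\le\frac12\tilde p_k^2+\frac12\,2^{-2^{k+1}}$. Choose $p_*$ so that $\tilde p_0\le\frac12$. Then $\tilde p_k\le2^{-2^k}$.

For $10L_k\le r<10L_{k+1}$, all sites of $B_r(x)$ are good at scale $k$, except with probability $(CQ_k)^dp_k$. This is at most $C_q(L_0/r)^q$, because $\ln(L_{k+1}/L_0)=O((k+1)^2)$. Applying (11) $\lfloor r/L_k\rfloor$ times proves (12). For $r<10L_0$ the bound is trivial. ∎

Three properties of localized points follow.

*The localized set is open.* At a localized point, use the periodic cube $B_{4L}(0)$ as the reference. By (3) and (9), with probability tending to one, $\Gamma>L^{-2d-1}$ and $M(x,u)<e^{-L/(2\xi)}$ for all $|x-u|\ge L-1$. Fix a large $L$. Both $\Gamma$ and $M$ are continuous in the parameters wherever $\Gamma>0$. By Fatou's lemma, the hypothesis of Lemma 3 holds in a neighborhood of the point.

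*The stiffness vanishes.* Let $\rho=L^{2-d}E_N''(0)$, where the derivative is with respect to a boundary twist. Positivity of $\Omega$ and the variational principle give $0\le\rho\le C$. By gauge invariance, $E_N''(0)$ equals the mixed derivative with respect to twists on two parallel cuts about $L/2$ apart. This is a sum of time integrals of connected correlations between hopping operators on the two cuts. By (3), (4) and (7), each correlation is at most $C\min(e^{-cL},e^{-\Gamma\tau})$, except with probability $O(L^{-\infty})$. With (9), the disorder average satisfies $[\rho]_{av}=O(L^{-\infty})$.

*The density exists and detects the gap.* Couple tori of sides $L$ and $L'\in[L,2L]$ so that their potentials agree on $B_{\lfloor L/2\rfloor-1}(0)$. Apply (10) with $XY=n_0$, using each torus as the reference for the other. By (3) and (9), their average densities differ by $O(L^{-\infty})$. Summing over dyadic sizes gives
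$$
[N]_{av}=\bar nL^d+O(L^{-\infty}).
$$
Suppose that $\bar n$ takes the same value at two localized points $\mu<\mu'$. The nonnegative integer $N(\mu')-N(\mu)$ then vanishes with probability tending to one, so all intermediate points are Mott. Hence every interval of localized, non-Mott points is a BG interval.

To verify the hypothesis of Lemma 3, we must convert a charge gap into spatial decay. We use the following form of the two-constants theorem. If $F$ is analytic with $|F|\le1$ in the unit disc, then
$$
\ln|F(z)|\le c(1-|z|)\int_{-1/2}^{1/2}\ln|F(s)|\,ds. \tag{14}
$$
Indeed, for $F\not\equiv0$, the function $-\ln|F|$ is a nonnegative harmonic function plus a sum of Green functions $\mathcal G(z,w)=\ln|(1-\bar wz)/(z-w)|$. Harnack's inequality handles the harmonic part. The Green functions satisfy $\mathcal G(z,w)\ge(1-|z|)(1-|w|)/8$ and $\int_{-1/2}^{1/2}\mathcal G(s,w)\,ds\le C(1-|w|)$.

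**Lemma 4.** *(a) Fix $0<\gamma<1$. If $\Gamma\ge r^{\gamma-1}$ and $|x-y|\ge r$, then $M(x,y)=O(r^{-\infty})$, uniformly in the torus and the potential.*

*(b) Fix $0<\delta<1$. If one of $\Gamma_\pm$ is at least $2\delta$ and the other is at least $\lambda\in(0,1]$, then $M(x,y)\le Ce^{-c\sqrt\lambda\,|x-y|}$, with $c,C$ depending on $\delta$.*

Part (a) adapts the clustering arguments of [17]. Part (b) uses an idea from the theory of heat kernels [18].

*Proof.* (a) Let $\Phi$ be $\Omega$, $b_y\Omega$ or $b_y^\dagger\Omega$. Writing $K^j\Phi$ in terms of nested commutators and using (5) gives $\|K^j\Phi\|\le C_j$. By (5) again, $\|\nu_z^ke^{-isH}\Phi\|\le C_k$ for all real $s$.

Replace $b_z$ by $\tilde b_z=b_z\mathbf 1[n_z\le r^{\gamma/4}]$ in all bonds touching $B_{r-1}(x)$, and call the resulting Hamiltonian $H'$. For $|s|\le r$, Duhamel's formula gives $\|(e^{-isH}-e^{-isH'})\Phi\|=O(r^{-\infty})$. Therefore, in
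$$
I(s)=\langle[e^{isH}b_xe^{-isH},b_y^\dagger]\rangle,
$$
we may replace first $b_x$ by $\tilde b_x$ and then $H$ by $H'$, with error $O(r^{-\infty})$.

For arbitrary self-adjoint on-site terms and bond terms of norm at most $J$, the Lieb–Robinson bound [19] states that
$$
\|[O(s),O']\|\le C\|O\|\|O'\|e^{CJ|s|-\mathrm{dist}(O,O')}
$$
for bounded operators on a site or a bond. Apply it to $H'$ restricted to $B_{r-1}(x)$, with $J=Cr^{\gamma/4}$, and restore the boundary bonds by Duhamel's formula. For $|s|\le r^{1-\gamma/2}$, the evolved $\tilde b_x$ differs in norm by $O(r^{-\infty})$ from an operator in that cube. Hence $I(s)=O(r^{-\infty})$ for these times. At all times $|I(s)|\le C$.

Write $I(s)=\int e^{-i\omega s}\Sigma(d\omega)$ and $g=r^{\gamma-1}$. The particle part of $\Sigma$ lies in $\omega\ge g$, and the hole part in $\omega\le-g$. The weight above $r/2$ is $O(r^{-\infty})$. Let $\chi$ be a smooth step, equal to 0 below $\frac12$ and to 1 above 1, and put
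$$
f(\omega)=e^{-\omega\tau}\chi(\omega/g)[1-\chi(\omega/r)].
$$
Uniformly in $\tau\ge0$, we have $|f^{(j)}|\le C_jg^{-j}$, and so $|\hat f(s)|\le C_jr(1+g|s|)^{-j}$. It follows that $\int f\,d\Sigma=\int\hat fI\,ds=O(r^{-\infty})$. This bounds the particle function in (2). The hole function is treated in the same way.

(b) Suppose that $\Gamma_-\ge2\delta$, and put $r=|x-y|$. Lowering all potentials by $\delta$ leaves $\Omega$ unchanged and makes both gaps at least $\delta$. By (a), the shifted system is its own reference, with $\theta\le\frac12$ at a fixed scale. Iterating (11) bounds its $M$ by $Ce^{-c_1r}$.

Undoing the shift only decreases the hole function. The particle function obeys
$$
G_+(\tau)=\langle b_xe^{-\tau K}b_y^\dagger\rangle\le Ce^{\delta\tau-c_1r}.
$$
It is thus at most $Ce^{-c_1r/2}$ for $\tau\le3\tau_0$, where $\tau_0=c_1r/(6\delta)$. It is also analytic and bounded for $\mathrm{Re}\,\tau>0$. Equation (14), with $\tau=\tau_0(1+z)/(1-z)$, gives $G_+(\tau)\le Ce^{-cr^2/\tau}$ for $\tau\ge\tau_0$. Combining this with $G_+(\tau)\le Ce^{-\lambda\tau}$ proves (b). ∎

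Next we show that a Mott point protects every realization of the disorder. This makes precise the Griffiths mechanism proposed in [1,7].

**Lemma 5.** *Let $[\mu_1,\mu_2]$ lie in a Mott interval. On each sufficiently large torus, one value of $N$ is the unique minimizer for all potentials with values in $[\mu_1-\Delta,\mu_2+\Delta]$ and $\max\mu_x-\min\mu_x\le2\Delta$. These potentials satisfy*
$$
\Gamma_+\ge\mu_2+\Delta-\max_x\mu_x,\qquad\Gamma_-\ge\min_x\mu_x-\mu_1+\Delta. \tag{15}
$$

*Proof.* Let $\mu$ be Mott, with $\epsilon\le1$ as in the definition. By Lemma 4(a), choose $\ell$ so that every reference with $\Gamma\ge\epsilon/4$ has $\theta\le\frac12$ at scale $\ell$.

Fix a pattern $w$ with $|w_x|\le\Delta$ on $B=B_{\ell-1}(0)$, and a tolerance $\epsilon'>0$. With probability tending to one, a large random torus contains a translate of $B$ on which $|v-w|\le\epsilon'$. Some realization therefore has both this property and $\Gamma\ge\epsilon$.

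Change its potential on that cube to the exact pattern. At either shift $\pm\epsilon/2$, all other sectors have $K\ge\epsilon/2$. By (4), the change is bounded as a quadratic form by $\epsilon'|B|(K+C)$. For small $\epsilon'$, the same sector remains minimal at both shifts, so the new system has $\Gamma\ge\epsilon/2$. After any shift by at most $\epsilon/4$, it is still a suitable reference.

Consequently, on any torus of side at least $2\ell$, Lemma 2 holds at every site with $\theta\le\frac12$, for every potential $\mu'+w_x$ with $|\mu'-\mu|\le\epsilon/4$ and $|w_x|\le\Delta$.

Suppose that such a potential has two minimizing sectors. By convexity we may take them to be $N$ and $N+1$. Put $\psi_x=\langle\Omega_N,b_x\Omega_{N+1}\rangle>0$. In (10), take $X=b_x(0)$ at a maximum of $\psi$, and $Y=b_y^\dagger(-\tau)$ outside the cube. Letting $\tau\to\infty$ gives $\psi_x\psi_y\le\frac12\psi_x\psi_y$, a contradiction.

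Finitely many such neighborhoods cover $[\mu_1,\mu_2]$. The potentials in the statement are exactly those of the form $\mu'+w_x$ with $\mu'\in[\mu_1,\mu_2]$ and $|w_x|\le\Delta$. They form a connected set, so the unique minimizer is constant on it. Shifting a potential within this set gives (15). ∎

Two Mott values of $\mu$ at distance at most $2\Delta$ share an admissible constant potential. By Lemma 5 they have the same $N$, so every point between them is Mott. Distinct Mott intervals are thus at least $2\Delta$ apart. In view of the properties of localized points, only localization remains to be shown in either theorem.

*Proof of Theorem 2.* We use the thin tails to obtain the initial estimate, as in one-particle band-edge localization [20]. First let $\mu_*$ be Mott. Define $\gamma\in(0,1)$ by $\alpha-d/(1-\gamma)=\alpha/\kappa$, and put
$$
\epsilon=c\Delta^\kappa,\qquad L_0=\lceil\epsilon^{-1/(1-\gamma)}\rceil+1.
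$$
The probability that some site of $B_{2L_0}(0)$ has $|v_x|>\Delta-2\epsilon$ is at most
$$
CL_0^d(\epsilon/\Delta)^\alpha\le Cc^{\alpha/\kappa}.
$$
If there is no such site, extend $v$ by zero to a large torus. For $|\mu-\mu_*|\le\epsilon$, Eq. (15) gives $\Gamma\ge\epsilon$. Lemma 4(a) then gives $\theta=O(L_0^{-\infty})$ at every site of $B_{L_0}(0)$. Since $D=C/\Delta$, all hypotheses of Lemma 3 hold when $c$ is small.

The resulting bound (12) is uniform over the Mott points. It passes to their limits by Fatou's lemma, because $\Gamma>0$ almost surely and $M$ is continuous there. ∎

For the uniform distribution this argument fails. Excluding potentials within $\epsilon$ of the edge gives a decay length of order $\epsilon^{-1/2}$, which in two dimensions is also the spacing of the excluded sites. We overcome this by lowering the potential at almost all sites, proving localization there, and continuing the bound analytically back to the true potential.

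*Proof of Theorem 1.* Let $\mu_*$ be an upper endpoint. For a lower endpoint, reverse the shifts and interchange particles and holes. Fix $\delta\in(0,1)$ with $\mu_*-2\delta$ in the Mott interval. Constants may now depend on $\delta$ and $\Delta$. For large $L$, put
$$
\epsilon_0=L^{-2.5},\qquad\epsilon=L^{-1.93},\qquad\lambda_1=L^{-1.9},\qquad\ell=\lfloor L^{0.96}\rfloor.
$$
Embed $B=B_{4L}(0)$ in a torus large enough for Lemma 5 to apply to $[\mu_*-2\delta,\mu_*-\epsilon_0]$. Every potential $\mu_*+w_x$ with $-\Delta\le w_x\le\Delta-\epsilon_0$ then has the same $N$, and
$$
\Gamma_-\ge2\delta,\qquad\Gamma_+\ge\Delta-\epsilon_0-\max_xw_x. \tag{16}
$$
Set $v=0$ outside $B$, and define
$$
S=\{x\in B:\ v_x>\Delta-2\epsilon\ \text{ or }\ v_x<-\Delta+3\lambda_1\},\qquad w_x(\lambda)=v_x-\lambda\mathbf 1_{x\notin S}.
$$
Let $H_\lambda$, $K_\lambda$ and $M_\lambda$ refer to the potential $\mu_*+w(\lambda)$. Let $\mathcal D$ be the disc $|\lambda-\lambda_1|<\lambda_1+\epsilon$. The middle half of its real diameter is an interval $\mathcal I\subset[\lambda_1/3,2\lambda_1]$.

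*Step 1: localization for $\lambda\in\mathcal I$.* The $w_x(\lambda)$, $x\in B$, are i.i.d. with a density of variation at most $3D$. Except with probability $C\epsilon\ell^d\le CL^{-0.01}$, no site of $B_{2\ell}(0)$ has $v_x>\Delta-2\epsilon$. In that case $-\Delta\le w_x(\lambda)\le\Delta-2\epsilon-\lambda$ on this cube.

Extending this pattern by zero gives, by (16), a reference with $\Gamma_-\ge2\delta$ and $\Gamma_+\ge\lambda$. Since $\sqrt\lambda\,\ell\ge cL^{0.01}$, Lemma 4(b) verifies the hypothesis of Lemma 3 at scale $\ell$. Thus, for $x\in B_L(0)$ and $|x-y|\in\{L-1,L\}$,
$$
M_\lambda(x,y)\le e^{-(L-1)/\ell}, \tag{17}
$$
except with probability $O(L^{-\infty})$, uniformly in $\lambda\in\mathcal I$.

By Fubini's theorem and Markov's inequality, with probability tending to one, (17) holds for all these pairs on at least half of $\mathcal I$. Since $d\le2$, we also have, with probability tending to one,
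$$
|S|\le L^{0.2},\qquad\max_xv_x\le\Delta-2\epsilon_0.
$$
Fix a realization with all three properties.

*Step 2: a bounded analytic continuation.* For every real $\lambda\in\mathcal D$, Eq. (16) applies to $w(\lambda)$. The sector $N$ is fixed and $\Gamma\ge\epsilon_0$. By (8), the gap within the sector is at least $\delta$.

We have $H_\lambda=H_0+\lambda(\sum_xn_x-\sum_{x\in S}n_x)$, and the total number is conserved. Second-order perturbation theory and (5) therefore bound the curvature of the ground energy by $|E''(\lambda)|\le C|S|^2$. Define, for complex $\lambda$,
$$
\tilde K_\lambda=H_\lambda-E(0)-\lambda E'(0).
$$
For real $\lambda\in\mathcal D$, this differs from $K_\lambda$ by a constant of size at most $C\lambda_1^2|S|^2\le L^{-3}$. For any $\lambda\in\mathcal D$, its Hermitian part is $\tilde K_{\mathrm{Re}\,\lambda}$. Hence, on all sectors and throughout $\mathcal D$,
$$
\|e^{-s\tilde K_\lambda}\|\le e^{s/L^3},\qquad s\ge0. \tag{18}
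$$

Let $\Omega$ be the ground state at $\lambda=0$, and put
$$
\Phi_s=e^{-s\tilde K_\lambda}\Omega,\qquad\Psi_\lambda=\int_L^{L+1}\Phi_s\,ds.
$$
Integrating $\partial_s\|\Phi_s\|^2=-2\langle\Phi_s,\tilde K_{\mathrm{Re}\,\lambda}\Phi_s\rangle$ gives $\int_L^{L+1}\langle\Phi_s,K_{\mathrm{Re}\,\lambda}\Phi_s\rangle\,ds\le C$. By (4), $\|b_z^\dagger\Psi_\lambda\|\le C$ for every $z$. For $0\le\tau\le L^3$, the function
$$
F(\lambda)=(b_x^\dagger\Psi_\lambda)^{T}\,e^{-\tau\tilde K_\lambda}\,b_y^\dagger\Psi_\lambda
$$
is therefore analytic and bounded by $C$ on $\mathcal D$. Here $T$ denotes transposition in the occupation basis. At $\lambda=0$ it equals $\langle b_xe^{-\tau K_0}b_y^\dagger\rangle$.

*Step 3: return to $\lambda=0$.* For real $\lambda$, the vector $\Psi_\lambda$ is a bounded multiple of the ground state of $H_\lambda$ plus a remainder $\Psi^\perp$. The gap within the sector gives $\|(K_\lambda+1)^{1/2}\Psi^\perp\|\le Ce^{-\delta L}$. By (4) and (18),
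$$
|F(\lambda)|\le C\,[M_\lambda(x,y)+e^{-\delta L}].
$$
By (17), this is at most $Ce^{-cL/\ell}$ on half of $\mathcal I$. The point $\lambda=0$ lies at relative distance at least $\epsilon/(2\lambda_1)$ from the boundary of $\mathcal D$. Equation (14) gives
$$
|F(0)|\le C\exp\Big(-c\,\frac{\epsilon}{\lambda_1}\frac L\ell\Big)\le C\exp(-cL^{0.01}).
$$
For $\tau>L^3$, Eq. (4) and $\Gamma\ge\epsilon_0$ give the bound $C\exp(-L^{1/2})$. The hole function is treated identically.

The torus at $\lambda=0$ is thus a reference for every site of $B_L(0)$, with $g=L^{-2.5}$ and $m=C\exp(-cL^{0.01})$. This holds with probability tending to one. For large $L$, Lemma 3 shows that $\mu_*$ is localized. Openness of the localized set and the separation of Mott intervals complete the proof. ∎

In summary, we have proved that a Bose glass adjoins both sides of every Mott lobe of the two-dimensional boson Hubbard model, however weak the disorder. For distributions with sufficiently thin edges, an insulating layer surrounds the whole lobe in any dimension, and its width is bounded below by a power of $\Delta$. For the uniform distribution, the tip of the lobe and the case $d\ge3$ remain unproved. Lemma 3 reduces localization at any such point to an estimate at one finite scale.

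---

[1] M. P. A. Fisher, P. B. Weichman, G. Grinstein and D. S. Fisher, Phys. Rev. B **40**, 546 (1989).

[2] J. Kisker and H. Rieger, Phys. Rev. B **55**, R11981 (1997).

[3] J.-W. Lee, M.-C. Cha and D. Kim, Phys. Rev. Lett. **87**, 247006 (2001).

[4] N. Prokof'ev and B. Svistunov, Phys. Rev. Lett. **92**, 015703 (2004); Ş. G. Söyler, M. Kiselev, N. V. Prokof'ev and B. V. Svistunov, Phys. Rev. Lett. **107**, 185301 (2011).

[5] J. K. Freericks and H. Monien, Phys. Rev. B **53**, 2691 (1996); P. B. Weichman and R. Mukhopadhyay, Phys. Rev. B **77**, 214516 (2008).

[6] L. Pollet, N. V. Prokof'ev, B. V. Svistunov and M. Troyer, Phys. Rev. Lett. **103**, 140402 (2009).

[7] V. Gurarie, L. Pollet, N. V. Prokof'ev, B. V. Svistunov and M. Troyer, Phys. Rev. B **80**, 214519 (2009).

[8] A. Klein and J. F. Perez, Commun. Math. Phys. **128**, 99 (1990); R. Seiringer and S. Warzel, arXiv:1512.05282.

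[9] A. Klein and J. F. Perez, Commun. Math. Phys. **147**, 241 (1992).

[10] B. Simon, Commun. Math. Phys. **77**, 111 (1980); E. H. Lieb, Commun. Math. Phys. **77**, 127 (1980).

[11] *Geometric Correlation Inequalities for the Quantum XY and Dimer models*, arXiv:2612.37706.

[12] E. H. Lieb and A. D. Sokal, Commun. Math. Phys. **80**, 153 (1981); J. Borcea and P. Brändén, Invent. Math. **177**, 541 (2009).

[13] P. Brändén, Adv. Math. **216**, 302 (2007); N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant and T.-D. Vuong, arXiv:2004.07220.

[14] D. Wei, arXiv:2609.26802.

[15] C. Rayudu and J. Takahashi, arXiv:2607.10765.

[16] H. von Dreifus and A. Klein, Commun. Math. Phys. **124**, 285 (1989).

[17] M. B. Hastings and T. Koma, Commun. Math. Phys. **265**, 781 (2006); T. Kuwahara and K. Saito, Phys. Rev. Lett. **127**, 070403 (2021).

[18] T. Coulhon and A. Sikora, Proc. London Math. Soc. **96**, 507 (2008).

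[19] B. Nachtergaele, H. Raz, B. Schlein and R. Sims, Commun. Math. Phys. **286**, 1073 (2009).

[20] W. Kirsch, P. Stollmann and G. Stolz, Random Oper. Stoch. Equ. **6**, 241 (1998).
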